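# Local limits of the sandpile identity element

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the microscopic structure of the sandpile identity element on a general planar domain in terms of the Hessian $A$ of its scaling limit. Outside countably many line segments of matrices, every finite pattern has a limiting frequency which depends only on $A$. The local limit is a mixture, with explicit weights, of a periodic Apollonian pattern and a quasi-periodic pattern generated by a rotation of the two-dimensional torus. On the exceptional segments, every local limit is a mixture of patterns periodic in at least one direction. The same results hold for the single-source sandpile. The main tool is a discrete Legendre transform which preserves recurrence.

## 1. Introduction

In the abelian sandpile model, each vertex of a finite set $E\subset\mathbb Z^2$ holds some grains of sand. A vertex with at least four grains topples by passing one grain to each neighbor, and grains which leave $E$ disappear. The recurrent configurations form a group under addition followed by stabilization [5]. On a large domain, the identity element of this group displays an intricate arrangement of patterns. The goal of this paper is to determine which patterns occur, and how often.

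Pegden and Smart [10, 11] showed that local averages of the identity converge to $\Delta u$, where $u$ solves an equation $D^2u\in\partial\Gamma$. Levine, Pegden and Smart [8] identified the surface $\partial\Gamma$. It consists of a cone over each circle of an Apollonian packing in the plane of trace 2, together with the residual set of the packing. The peak $P$ of each cone carries a periodic pattern $p_P$, which appears wherever $D^2u=P$ [11]. Melchionna [9] deduced that $p_A$ fills most of the identity element of the ellipse
$$E_{A,N}=\{x\in\mathbb Z^2:\tfrac12x\cdot Ax<N\}$$
when $A$ is a peak. For other matrices his simulations showed either stripes or no evident pattern, and he asked what happens on the sides and at the base of the cones.

Microscopic results are available in some other special settings. The line defects observed in [3] were constructed on the background of 3's by Kalinin and Shkolnikov [7]. Kaiser [6] proved that the identity on a square of even side has a macroscopic central square of 2's. A connection with square-triangle tilings is discussed in [4]. However, the peaks are only a countable subset of $\partial\Gamma$, and to our knowledge the sandpile at a general point of this surface has not been described.

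Call $A$ *resonant* if $Ay\in\mathbb Z^2$ for some nonzero $y\in\mathbb Z^2$. Every centered ellipse is given by a matrix $A\in\partial\Gamma$, and the resonant shapes lie on countably many curves. Here is a special case of our main result, Theorem 4.2.

**Theorem.** *Let $A\in\partial\Gamma$ be positive definite and nonresonant. As $N\to\infty$, the identity element of $E_{A,N}$, seen from a uniformly chosen vertex, converges in law.*

- *If $\operatorname{tr}A=2$, the limit is $x\mapsto\Phi_A(m+Ax)$. Here $\Phi_A:\mathbb R^2/\mathbb Z^2\to\{0,1,2,3\}$ is a Borel function and $m$ is uniform on the torus.*
- *Otherwise write $A=\theta P+(1-\theta)A_0$, where $P$ is the peak of the cone containing $A$ and $A_0$ lies on its base. The limit is a uniform translate of $p_P$ with probability $\theta$, and is $\Phi_{A_0}(m+A_0x)$ with probability $1-\theta$.*

Thus the identity on a typical ellipse separates into a periodic phase and a quasi-periodic phase. For example, on $\{2x_1^2+x_1x_2+x_2^2<N\}$, the proportion of $2\times2$ blocks which consist entirely of 3's tends to $(10-6\sqrt2)/7$.

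We prove this by classifying the ergodic random recurrent functions on $\mathbb Z^2$. After a quadratic is subtracted, such a function is saddle shaped, and we define its Legendre transform as the height of a mountain pass. The transform is again recurrent, and it determines the original function by a substitution rule. Iterating gives a continued fraction algorithm for sandpiles. The transform is modeled on the minimax critical values of symplectic topology [13], and our uniqueness proof is a coincidence argument in the spirit of Rauzy fractals [1].

Section 2 collects preliminaries. Section 3 introduces the boundary value problem for the identity and reduces its local limits to ergodic states. Section 4 states and proves the main results, and Section 5 discusses what remains open.

## 2. Preliminaries

### 2.1. Recurrent functions

Functions on $\mathbb Z^2$ are integer valued unless stated otherwise. Paths and components use nearest-neighbor edges, while a $*$-path may also take diagonal steps. We identify a face with its center in $(\mathbb Z+\frac12)^2$.

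The first differences $\partial_1h,\partial_2h$ live on edges. The second differences $h_{11},h_{22}$ live on vertices, and $\Delta h=h_{11}+h_{22}$. The mixed difference $h_{12}$ lives on faces. For a face $f$, the vector $\nabla h(f)$ consists of the mean of its two horizontal differences and the mean of its two vertical differences.

A function $v$ is *recurrent* in $X\subset\mathbb Z^2$ if $\Delta v\le3$ on $X$ and this bound fails for $v-1_Z$ whenever $Z\subset X$ is finite and nonempty. Equivalently, $\Delta v$ is a stable sandpile with no forbidden subconfiguration in $X$. In particular $0\le\Delta v\le3$.

We usually work with $h=v-q$, where
$$q=\tfrac12x_1(x_1+1)+\tfrac12x_2(x_2+1).$$
We also use the harmonic polynomial $Q=\frac12x_1(x_1+1)-\frac12x_2(x_2+1)$. The Legendre transform requires a slightly more general notion of recurrence.

**Definition 2.1.** Let $K\subset\mathbb Z$ be a nonempty interval. A vertex is *$K$-unstable* for $h$ if
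$$h_{11}\ge1+\kappa\quad\text{and}\quad h_{22}\ge1-\kappa\qquad\text{for some }\kappa\in K.$$
The function $h$ is *$K$-stable* if it has no such vertex. It is *$K$-recurrent* if it is $K$-stable and $h-1_Z$ is not $K$-stable for any finite nonempty $Z$.

Thus $v$ is recurrent in $\mathbb Z^2$ exactly when $v-q$ is $\mathbb Z$-recurrent. The minimum of two $K$-stable functions is $K$-stable, and the usual comparison principle holds.

**Lemma 2.2.** *If $h$ is $K$-recurrent and $h'$ is $K$-stable, then no set $\{h-h'\ge c\}$ has a finite component.*

*Proof.* Otherwise let $Z$ be the part of such a component where $h-h'$ attains its maximum $M$. Then $h-1_Z$ equals $h'+M-1$ on $Z$ and is at most $h'+M-1$ at the neighbors of $Z$. So it has no unstable vertex in $Z$. Outside $Z$, its second differences are at most those of $h$. This contradicts recurrence. ∎

### 2.2. Integer superharmonic matrices

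Let $\Gamma$ be the set of symmetric matrices $A$ for which some $v$ satisfies $\Delta v\le3$ and $v\ge\frac12x\cdot Ax+o(|x|^2)$. Consider the Apollonian packing generated by the lines $x_1=2j$ and the unit circles centered at $(2j+1,0)$, for $j\in\mathbb Z$. To its circle with center $(c_1,c_2)$ and radius $r$, associate the *peak*
$$P=\mathrm{Id}+\frac12\begin{pmatrix}r+c_1&c_2\\c_2&r-c_1\end{pmatrix}.$$

**Proposition 2.3** ([8, 11]).

1. *$A\in\Gamma$ if and only if $\operatorname{tr}A\le2$ or $A\le P$ for some peak $P$.*
2. *Each peak $P$ is rational. There is a recurrent function $o_P$ which is the sum of a doubly periodic function and a quadratic polynomial with Hessian $P$.*
3. *Suppose $v$ is recurrent in $\mathbb Z^2$ and $v-o_P=o(|x|^2)$. For every $R$, there is a density-one set of vertices $x$ such that, on $B_R(x)$, the function $v$ is a translate of $o_P$ plus an affine function.*

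The pattern of the introduction is $p_P=\Delta o_P$. By part 1, matrices in $\partial\Gamma$ have trace at least 2, and those of trace 2 are limits of peaks. Every other $A\in\partial\Gamma$ lies below exactly one peak $P$, and
$$A=\theta P+(1-\theta)A_0,\qquad A_0=P-r\,w\otimes w,\qquad |w|=1,\quad 0<\theta\le1.\tag{2.1}$$

If $\theta<1$, then $A$ is resonant exactly when $w$ has rational direction, and the same holds for $A_0$. Indeed, if $Ay\in\mathbb Z^2$, then $(P-A)y$ is a rational vector parallel to $w$, and it vanishes only if $y\perp w$. Conversely, if $w$ has rational direction, take $y\perp w$ with $Py\in\mathbb Z^2$. A resonant matrix of trace 2 is rational.

### 2.3. States

A *$K$-state* is an ergodic, translation-invariant probability measure on $K$-recurrent functions modulo integer affine functions, with integrable second differences. Its *Hessian* is the matrix of mean second differences. A *sandpile state* is the law of $v=h+q$ for a $\mathbb Z$-state $h$. The uniform translate of $o_P$ is a sandpile state, denoted $\mu_P$. We often identify a state with a sample from it and omit the words "almost surely".

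The group $\mathbb Z^4$ acts on functions modulo constants by $(y,z)h=h(\cdot+y)-z\cdot x$. Adding all integer linear functions to a state gives a $\mathbb Z^4$-invariant $\sigma$-finite measure $\nu$. Place an object attached to a face $f$ at the point
$$\pi(f)=(f,\nabla h(f))\in\mathbb R^4,$$
and treat vertices and edges similarly. The mean number of such objects per vertex is their intensity in $\mathbb R^4$ under $\nu$. We call it their *density*. The mass transport principle for $\mathbb Z^4$ applies to these densities.

**Lemma 2.4.** *Let $h$ be a $K$-state with Hessian $A$.*

1. *The function $h_{12}$ is constant or takes two consecutive values.*
2. *The first differences of $h$ at $x$ equal $Ax+o(|x|)$.*
3. *If $0\in K$, then $h_{11}h_{22}$ does not take both positive and negative values.*
4. *There is an acyclic orientation of $\mathbb Z^2$, jointly stationary with $h$, such that at each vertex*
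$$h_{11}+\mathrm{out}_1\ge1+\kappa,\qquad h_{22}+\mathrm{out}_2\ge1-\kappa\qquad\text{for some }\kappa\in K.\tag{2.2}$$
*Here $\mathrm{out}_j$ counts outgoing edges parallel to $e_j$. Consequently $\operatorname{tr}A\ge0$, and equality holds in (2.2) if $\operatorname{tr}A=0$.*

*Proof.* (1) We use the counting argument of Burton and Keane [2]. Fix $(y,z)\in\mathbb Z^4$, and put $h'=(y,z)h$ and $g=h'-h$. For $c\in\mathbb Z$, consider the dual edges separating $\{g>c\}$ from $\{g\le c\}$. They form a graph with no leaves and, by Lemma 2.2, no cycles. The number of its branch points in a box is therefore at most the number of its edges leaving the box.

Summing over $c$, the expected number of branch points in a box of side $R$ is $O(R)$. By stationarity, there are none.

If two values of $h_{12}$ differ by at least 2, we can choose $(y,z)$ so that, with positive probability, two opposite corners of a given face have larger $g$ than both other corners. That face is a branch point, a contradiction.

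(2) By part 1, $R^{-1}\partial_1h(Rx)$ is uniformly Lipschitz in $x_2$. By the ergodic theorem, the integrals of its two partial derivatives over rectangles converge to those of $A_{11}$ and $A_{12}$, uniformly over rectangles in a bounded set. Averaging over short vertical segments gives locally uniform convergence to $(Ax)_1$. The other coordinate is symmetric.

(3) At a vertex with $h_{11}h_{22}>0$, stability makes both factors negative. Recurrence gives $\Delta h\ge-2$, so both equal $-1$. Suppose that vertices with, say, $h_{11}\ge1$ and $h_{22}\le-1$ also occur. Then for some $(y,z)$, a positive density of vertices $x$ satisfy
$$\Delta h(x)=-2,\qquad g(x\pm e_1)>g(x)\ge g(x\pm e_2).$$
For each such $x$, add to the graph of level $c=g(x)$ a chord through $x$ joining the midpoints of the dual edges on its left and right. This creates branch points, so it suffices to show that the enlarged graph has no cycles.

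Suppose it bounds a region, and let $Z$ be the finite set of vertices whose dual cells meet the region. By Lemma 2.2, $g\le c$ on $Z$. The set $Z\cap\{g<c\}$ is a union of components of $\{g<c\}$, so in fact $g=c$ on $Z$.

A vertex of $Z$ with a chord has a vertical neighbor in $Z$, so $\Delta(h-1_Z)\le1$ there. At every other vertex of $Z$, the function $h'-c-1$ touches $h-1_Z$ from above. Thus $h-1_Z$ is $K$-stable, a contradiction.

(4) We use Dhar's burning algorithm [5]. Start with a box $Z$. Repeatedly remove a vertex which is $K$-unstable for $h-1_Z$, and direct toward it the edges from its neighbors remaining in $Z$. This gives an acyclic orientation satisfying (2.2) inside the box. Average over translations and take a weak limit as the box grows. The last assertions follow from $\mathbb E(\mathrm{out}_1+\mathrm{out}_2)=2$. ∎

## 3. The sandpile boundary value problem

Let $\Omega\subset\mathbb R^2$ be bounded and open and satisfy the exterior ball condition. Let $v_n$ be the least function with
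$$\Delta v_n\le3\ \text{ on }\mathbb Z^2\cap n\Omega,\qquad v_n\ge0\ \text{ elsewhere}.$$
Then $v_n$ is recurrent in $n\Omega$, and $\Delta v_n$ is the identity element [9, Section 3]. The functions $n^{-2}v_n(n\,\cdot)$ converge uniformly to the unique viscosity solution of $D^2u\in\partial\Gamma$ with zero boundary values; see [10] and [11, Section 2], where the bound 3 is replaced by 2. For the ellipse given by $A\in\partial\Gamma$, this solution is $\frac12x\cdot Ax-1$.

We will use only the following property, for an open set $\Omega$ and a sequence of scales $n\to\infty$:

**(H)** For each compact $X\subset\Omega$, the function $v_n$ is eventually recurrent in $\mathbb Z^2\cap nX$, and $n^{-2}v_n(n\,\cdot)\to u$ uniformly on $X$.

A *local limit* is a family $(\mu_x)_{x\in\Omega}$ of probability measures such that, along a subsequence,
$$n^{-2}\sum_{y\in\mathbb Z^2}\chi(y/n)\,F(v_n(y+\cdot))\longrightarrow\int\chi(x)\,\mu_x(F)\,dx\tag{3.1}$$
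for all $\chi\in C_c(\Omega)$ and all bounded functions $F$ of finitely many second differences.

**Lemma 3.1.** *Under (H), every subsequence has a local limit. For almost every $x$, the measure $\mu_x$ is a mixture of sandpile states. Their Hessians belong to $\partial\Gamma$, have mean $D^2u(x)$, and lie on a single line whose direction has rank one.*

*Proof.* We adapt the determinant argument for gradient Young measures; see [12]. Put
$$J_A(v)=(v_{11}-A_{11})(v_{22}-A_{22})-(v_{12}-A_{12})^2,$$
evaluated at the origin and the face $(\frac12,\frac12)$. This is bounded above on recurrent functions.

For a finitely supported real function $\psi$, summation by parts gives
$$\sum\psi_{11}\psi_{22}=\sum\psi_{12}^2,\qquad\text{and hence}\qquad\sum|D^2\psi|^2=\sum(\Delta\psi)^2.\tag{3.2}$$
Suppose that $v$ is recurrent in $B_{2R}$ and is within $\varepsilon R^2$ there of a quadratic polynomial $\ell$ with Hessian $A$. Since $\Delta v$ is bounded, the interior gradient estimate gives $|\nabla(v-\ell)|\le C\sqrt\varepsilon R$ in $B_{3R/2}$, for $\varepsilon\le1$ and large $R$. Apply (3.2) to smooth cutoffs of $v-\ell$. For fixed $\chi\in C_c^\infty(B_1)$, we obtain
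$$\sum_{B_R}|D^2v|^2\le CR^2,\qquad\Big|\sum_y\chi(y/R)^2J_A(v(y+\cdot))\Big|\le C\sqrt\varepsilon R^2.\tag{3.3}$$

The first bound needs only $v=O(R^2)$, so it applies locally to $v_n$. Hence local limits exist. For almost every $x$, the measure $\mu_x$ is stationary, is supported on recurrent functions, and has square-integrable second differences with mean $A=D^2u(x)$.

Since $\Delta u$ is bounded, $u$ has a second-order Taylor expansion almost everywhere. The second bound in (3.3), Fatou's lemma and Lebesgue differentiation therefore give $\mu_x(J_A)\ge0$ for almost every $x$.

Consider an ergodic component of $\mu_x$, with Hessian $B$. By Lemma 2.4(2) and (3.3), it has $\mathbb EJ_B=0$, so $\mathbb EJ_A=\det(B-A)$. For two independently chosen components,
$$\mathbb E\det(B-B')=2\,\mathbb E\det(B-A)\ge0.$$
On the other hand, Lemmas 2.2 and 2.4(2) show that $B\in\partial\Gamma$ and that $B-B'$ cannot be definite. Hence $\det(B-B')=0$ almost surely. Symmetric $2\times2$ matrices with pairwise singular differences are collinear. ∎

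## 4. Main results

### 4.1. Statements

A state is *periodic* if a nonzero element of $\mathbb Z^4$ fixes its samples modulo constants. For a sandpile state, this means that $v(\cdot+y)-v$ is affine for some $y\ne0$. In particular, $\Delta v$ then has period $y$ and the Hessian is resonant.

**Theorem 4.1.**

1. *Every sandpile state with resonant Hessian $A$ is periodic. If $A$ has the form (2.1) with $\theta<1$, the period can be taken orthogonal to $w$.*
2. *A nonresonant matrix $A$ is the Hessian of a sandpile state if and only if $A\in\partial\Gamma$ and $\operatorname{tr}A=2$. This state $\mu_A$ is unique, and it is the weak limit of $\mu_P$ as the peaks $P$ tend to $A$. Under $\mu_A$,*
$$\Delta v(x)=\Phi_A(m+Ax)$$
*for a Borel function $\Phi_A$ on $\mathbb R^2/\mathbb Z^2$ and a uniform point $m$ of this torus.*

For a nonresonant matrix of the form (2.1), define
$$\mu_A=\theta\mu_P+(1-\theta)\mu_{A_0}.$$

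**Theorem 4.2.** *Assume (H), and let $\Omega_0$ be the set where $D^2u$ is a peak or is nonresonant. Every local limit satisfies*
$$\mu_x=\mu_{D^2u(x)}\qquad\text{for almost every }x\in\Omega_0.$$
*Thus, along the full sequence, the rescaled indicator of each finite pattern in $\Delta v_n$ converges weakly-$*$ on $\Omega_0$ to its probability under $\mu_{D^2u(x)}$. For almost every $x\notin\Omega_0$, the measure $\mu_x$ is a mixture of periodic states.*

We first construct the Legendre transform and use it to renormalize states. We then show that a nonperiodic sandpile state has density 2, and finally that such a state is determined by its Hessian. In Sections 4.2–4.5, $A$ denotes the Hessian of $h$, so density 2 corresponds to trace zero.

### 4.2. A discrete Legendre transform

For $p\in\mathbb R^2$, write $h^p(x)=h(x)-p\cdot x$. A *plateau* of a function is a component of one of its level sets.

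**Lemma 4.3.** *Let $z,z'\in\mathbb Z^2$ and $p=(z+z')/2$.*

1. *Suppose $h$ is $\{0\}$-stable and $|z-z'|_\infty\le1$. Then no finite plateau of $h^p$ has all its neighbors higher. Every vertex starts a path to infinity along which both $h^z$ and $h^{z'}$ are nonincreasing.*
2. *Suppose $h$ is $K$-recurrent and $|z-z'|_1=1$. Then no finite plateau of $h^p$ has all its neighbors lower. Every vertex starts a path to infinity along which both $h^z$ and $h^{z'}$ are nondecreasing.*

*Proof.* In part 1, a vertex maximizing $x_1+x_2$ on such a plateau would have $h_{11},h_{22}\ge1$.

In part 2, take $z'=z+e_1$. Such a plateau would be a vertical segment, say in column $i$. This contradicts Lemma 2.2 with $h'=z\cdot x+\max(x_1,i)$.

It follows that infinite monotone paths exist for $h^p$. By integrality, they are also monotone for $h^z$ and $h^{z'}$. ∎

Call $h$ *hyperbolic*, with Hessian $A$, if $\det A<0$ and its first differences equal $Ax+o(|x|)$. Let $n_-$ and $n_+$ be unit eigenvectors for the negative and positive eigenvalues of $A$. A *crossing* is a bi-infinite path whose ends have directions $n_-$ and $-n_-$. Define
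$$Th(z)=\min_{\text{crossings }\gamma}\ \max_{x\in\gamma}h^z(x),\qquad T^-h(z)=Th(-z),\qquad z\in\mathbb Z^2.$$
For a fixed Hessian, $T$ is monotone and commutes with adding constants. It also intertwines the actions of $(y,z)$ and $(z,-y)$.

For each $\varepsilon>0$, outside a ball of radius $\varepsilon|z|+C_\varepsilon$ about $A^{-1}z$, the differences of $h^z$ equal $Ax-z$ up to relative error $\varepsilon$. There, monotone lattice paths can follow the gradient flow of the quadratic saddle. This has two consequences.

**(F1)** Every sufficiently distant vertex of $\{h^z\le c\}$ starts a path with limiting direction $\pm n_-$, along which $h^{z'}$ strictly decreases for all $|z'-z|_\infty\le1$. So if $c<Th(z)$, the set $\{h^z\le c\}$ has exactly two infinite components, one for each sign. By planar duality, they are separated by a $*$-path in $\{h^z>c\}$ whose ends have directions $\pm n_+$. Similarly, distant vertices of $\{h^z\ge c\}$ start increasing paths with direction $\pm n_+$, and this set has exactly two infinite components if $c>Th(z)$.

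**(F2)** As $|z|\to\infty$, an optimal crossing can be chosen to follow the line $A^{-1}z+\mathbb Rn_-$ outside a ball of radius $o(|z|)$ about $A^{-1}z$, and its maximum lies in that ball. Using this crossing for neighboring values of $z$ shows that $Th$ is hyperbolic with Hessian $-A^{-1}$. Likewise, if $h-h'$ is finitely supported, or is $o(|x|)$, then so is $Th-Th'$.

The next lemma is the reason the transform is useful for sandpiles.

**Lemma 4.4.** *Let $h$ be hyperbolic and $\{0\}$-stable.*

1. *$Th$ is $\{0\}$-stable.*
2. *If $h$ is also $\{-1\}$-stable, then $Th$ is $\{1\}$-stable.*
3. *If $h$ is also $\{-1\}$-stable, and $|\sum_Rh_{12}|\ge\operatorname{area}(R)-2$ for every lattice rectangle $R$, then $(Th)_{11}\le2$.*

*Parts 2 and 3 remain true when the two coordinates, and the sets $\{1\}$ and $\{-1\}$, are exchanged.*

*Proof.* We work at $z=0$ and assume $Th(0)=0$. By Lemma 4.3 and (F1), the set $\{h<0\}$ has exactly two components, $L_1$ and $L_2$. A *bridge* is a path in $\{h=0\}$ with one end adjacent to each. An optimal crossing contains a bridge.

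For every bridge $\omega$ and unit lattice vector $e$,
$$Th(e)\le\max_{x\in\omega}(-e\cdot x).\tag{4.1}$$
Indeed, stepping from an end of $\omega$ to a negative neighbor does not increase $h^e$. From there, Lemma 4.3(1) and (F1) extend the path inside $L_1$ and $L_2$ to a crossing without increasing $h^e$.

Every component of the zeros of $h$ within a coordinate quadrant has a negative neighbor. For an infinite component, this follows from (F1). For a finite component with no negative neighbor, a vertex extreme in the outward diagonal direction would have $h_{11},h_{22}\ge1$.

Call a coordinate half-plane *free* if it contains no bridge. In a free half-plane, each component of zeros is adjacent to exactly one $L_i$, and we give its vertices the label $i$. By the previous paragraph, the labels from two perpendicular free half-planes agree on their intersection.

(1) Suppose $(Th)_{11},(Th)_{22}\ge1$ at the origin. Translating $h$ adds a linear function to $Th$, so we may assume $Th(e_j)=0$ and $Th(-e_j)\ge1$. By (4.1), the four half-planes $x_j\le0$ and $x_j\ge1$ are free. Their labels are consistent, and every edge lies in one of them. The label is therefore constant along any bridge, a contradiction.

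(2) Suppose $(Th)_{11}\ge2$ and $(Th)_{22}\ge0$. We may assume $Th(\pm e_1)\ge1$ and $Th(\pm e_2)\ge0$. Then the half-planes $x_1\ge0$, $x_1\le0$, $x_2\ge1$ and $x_2\le-1$ are free.

Since a bridge exists, the first two labelings disagree at some zero in the column $x_1=0$. The last two force this zero to be the origin. The origin then has no negative neighbor, and neither of its vertical neighbors is a zero. So $h_{11}(0)\ge0$ and $h_{22}(0)\ge2$, contrary to $\{-1\}$-stability.

(3) If $(Th)_{11}\ge3$, we may likewise assume that $x_1\ge0$ and $x_1\le1$ are free. Let $Z\ne\emptyset$ be the set of zeros in columns 0 and 1 where the two labels disagree. Its vertices have no negative neighbors, so $Z$ is finite. It contains every adjacent zero in these columns.

Take a maximal vertical segment in $Z$, of length $\ell$. By $\{-1\}$-stability, $\ell\ge1$. Its endpoints have $h_{22}\ge1$, so by $\{0\}$-stability their horizontal neighbors are zeros. Thus $h$ vanishes at the corners of a $2\times\ell$ rectangle, which forces $\ell=1$. The same reasoning applies to the adjacent segment in the other column. Hence $h$ vanishes at the corners of a $3\times1$ rectangle, a contradiction. ∎

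**Lemma 4.5.** *If $h$ is hyperbolic and $\{0\}$-stable, then $T^-Th\le h$. If $h$ is also $K$-recurrent, then $T^-Th=h$. The same holds for $TT^-$.*

*Proof.* It suffices to work at $x=0$ with $h(0)=0$.

Suppose $T^-Th(0)>0$. By (F1) for $Th$, there is a $*$-path of points $z$ with $Th(z)>0$, whose ends have directions $\pm n_-$. For each such $z$, the origin lies in one of the two infinite components of $\{h^z\le0\}$, and so acquires a sign. By Lemma 4.3(1) and (F1), consecutive points $z$ give the same sign. But when $z$ is far out in direction $\pm n_-$, the function $h^z$ is nonpositive on a staircase from the origin in direction $\pm n_-$. So the two ends give opposite signs, a contradiction.

If $T^-Th(0)<0$, there is a nearest-neighbor path in $\{Th<0\}$ whose ends have directions $\pm n_+$. Repeat the argument with the sets $\{h^z\ge0\}$ and Lemma 4.3(2). Finally, $T$ commutes with $x\mapsto-x$, so $TT^-=T^-T$. ∎

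### 4.3. Renormalization

Suppose $h$ is $K$-recurrent with $0\in K$, that $h_{12}\in\{0,1\}$, and that its differences equal $Ax+o(|x|)$ with $A_{12}>0$. Call a face *marked* if $h_{12}=1$ there.

For half-integers $x_1$ and $p_1$, the column $x_1$ contains exactly one marked face $f$ with $\nabla_1h(f)=p_1$. Write
$$\pi(f)=(x_1,X,p_1,Y),\qquad X=X(x_1,p_1),\quad Y=Y(x_1,p_1).$$
Fix $p_1$, and let $f,f'$ be the corresponding faces in columns $i-\frac12$ and $i+\frac12$. Let $S$ be the set of vertices of column $i$ between their heights, and let $\delta Y$ be the increment of $Y$ from $f$ to $f'$. Reading off the differences of $h$ along column $i$ gives
$$\begin{array}{lll}
f'\text{ below }f:&h_{11}\ge1\text{ on }S,&\delta Y=1-\sum_Sh_{22},\\
f'\text{ level with }f:&S=\emptyset,&\delta Y=1,\\
f'\text{ above }f:&h_{11}\le-1\text{ on }S,&\delta Y=1+\sum_Sh_{22}.
\end{array}\tag{4.2}$$

In the first case, stability gives $h_{22}\le0$ on $S$. In the third, suppose $\sum_Sh_{22}\le-2$. Choose an integer $z_2$ strictly between the vertical differences at the two ends of $S$. Then $h^{(p_1,z_2)}$ has a plateau in $S$ with all neighbors lower, contrary to Lemma 4.3(2). Therefore
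$$\delta Y\ge0,\quad\text{with equality only if }f'\text{ is above }f.\tag{4.3}$$

**Lemma 4.6** (Substitution rule). *Suppose in addition that $\det A<0$, and let $H=Th$. For each face $p$, the marked faces $f$ with $\nabla h(f)=p$ form a run of $-H_{12}(p)$ consecutive faces in direction $(1,1)$, centered at $-\nabla H(p)$.*

*Proof.* Fix $z\in\mathbb Z^2$ and $p_1=z_1+\frac12$. The asymptotics of $h$ give
$$Y(x_1,p_1)=-\frac{\det A}{A_{12}}\,x_1+o(|x_1|).\tag{4.4}$$
By (4.3), there is a unique column $i$ across which $Y$ passes from below $z_2$ to above $z_2$. We claim that $H(z+e_1)-H(z)=-i$.

Consider $F=h^{(p_1,z_2)}$ on column $i$, with $f,f'$ as above. The left neighbor of a vertex has higher value if the vertex is below $f$, and lower value if it is above $f$. The right neighbor has lower value below $f'$ and higher value above $f'$. Also $\partial_2F\le0$ at the height of $f$, and $\partial_2F\ge0$ at the height of $f'$.

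It follows that $F$ is constant on a segment of column $i$ with four neighbors which are, in cyclic order, higher, lower, higher and lower:

- If $f$ and $f'$ are level, take their common edge.
- If $f'$ is below $f$, start at a maximum of $F$ on $S$. Both horizontal neighbors are higher. Move up, and also down, along edges where $F$ is constant until a lower neighbor appears.
- If $f'$ is above $f$, argue in the same way from a minimum of $F$ on $S$.

By Lemma 4.3 and (F1), these four neighbors start monotone paths to infinity. The two descending paths are separated by the two ascending ones, and conversely. So the descending paths form a crossing, and every crossing meets the union of the segment and the ascending paths. All four are monotone for $h^z$ and $h^{z+e_1}$ as well. Thus both $H(z)$ and $H(z+e_1)$ are attained on the segment, which proves the claim.

By the claim, the first coordinates of the marked faces with gradient $p$ are exactly the half-integers between the values of $-\partial_1H$ on the bottom and top edges of $p$. The symmetric statement holds for the second coordinates. By (4.3), the two coordinates increase together. ∎

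Call a $K$-state *reduced* if $\{0,1\}\subset K$ and
$$A=\begin{pmatrix}a&\beta\\\beta&-b\end{pmatrix},\qquad a\ge0,\quad b\le1,\quad0\le\beta<1.$$
Then $h_{12}\in\{0,1\}$ by Lemma 2.4(1). Since $\operatorname{tr}A\ge0$, any $\mathbb Z$-state becomes reduced after subtracting $\lfloor A_{11}\rfloor Q+\lfloor A_{12}\rfloor x_1x_2$.

Two symmetries act on reduced states with $\beta>0$:
$$\sigma h=x_1x_2+h(x_1,-x_2),\qquad\rho h=Q+h(x_2,x_1).$$
The first replaces $\beta$ by $1-\beta$ and exchanges marked and unmarked faces. The second replaces $(a,b,K)$ by $(1-b,1-a,1-K)$, so it allows us to arrange $a+b\le1$.

**Proposition 4.7.** *Let $h$ be a reduced $K$-state with $\beta>0$, and suppose $a+b\le1$ or $b\le0$. Put $d=-\det A$. Then $0<d\le\beta$. With $k=\lfloor\beta/d\rfloor\ge1$, the* child
$$h^+(z)=Th(z_2,-z_1)-kz_1z_2$$
*is a reduced $K^+$-state, where $K^+=K\cap\{-1,0,1\}$. Its parameters are*
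$$a^+=a/d,\qquad b^+=b/d,\qquad\beta^+=\beta/d-k.$$
*Its invariant measure is the image of $\nu$ divided by $d$.*

*Proof.* **The bounds on $d$.** Root the state at a marked face. Moving the root from $f$ to $f'$ preserves the resulting probability measure. By the ergodic theorem and (4.4),
$$\mathbb E\,\delta Y=d/\beta.\tag{4.5}$$
If $a=0$, then $d=\beta^2>0$. If $a>0$, the first case of (4.2) has positive probability, so again $d>0$.

Next, $d=ab+\beta^2$. If $b\le0$, then clearly $d\le\beta$ and $b\le d$. Otherwise $0<b\le1-a$. Compare $h$ with the stable functions $\frac12x_1(x_1+1)+jx_1x_2$, for $j=0,1$. Lemma 2.2 gives
$$b^2\le(1-a)b\le\min(\beta,1-\beta)^2.$$
Hence $ab\le(1-b)b\le\beta(1-\beta)$, and again $d\le\beta$ and $b\le d$.

**Every run is nonempty.** If $h_{11}h_{22}$ took negative values, then by Lemma 2.4(3) it would take no positive values. Then (4.2) would give $\delta Y\ge1$, strictly with positive probability, contradicting (4.5). So $h_{11}h_{22}\ge0$, and (4.2) gives $\delta Y\le1$. By Lemma 4.6, $H=Th$ satisfies $H_{12}\le-1$ everywhere.

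**Recurrence.** By Lemma 4.4, $H$ is $(-K^+)$-stable. Suppose $\tilde H=H-1_Z$ is too, with $Z$ finite, and put $\tilde h=T^-\tilde H$.

Parts 1 and 2 of Lemma 4.4 show that $\tilde h$ is $K^+$-stable. Since $H_{12}\le-1$, the function $\tilde H$ satisfies the rectangle condition in part 3. That part excludes instability of $\tilde h$ for all $\kappa\in K$ with $|\kappa|\ge2$. Thus $\tilde h$ is $K$-stable.

By Lemma 4.5 and (F2), $h-\tilde h$ is nonnegative and finitely supported, so it vanishes by Lemma 2.2. Therefore $H=T\tilde h=TT^-\tilde H\le\tilde H$, and $Z$ is empty. So $H$ is $(-K^+)$-recurrent, and $h^+$ is $K^+$-recurrent.

**Stationarity.** The image of $\nu$ is invariant and ergodic under $\mathbb Z^4$. Send each horizontal edge $(z,z+e_1)$ to the face $f$ in the proof of Lemma 4.6. Each marked face receives $\delta Y$ edges. By (4.5) and mass transport, these edges have density $d$. Thus the image of $\nu$, taken modulo linear functions, has total mass $d$.

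Finally, $H_{11}$ and $H_{22}$ are bounded below by recurrence, and $H_{12}$ is bounded above. Their box averages converge to the entries of $-A^{-1}$, by (F2). So they are integrable with these means. ∎

We call the face of $h^+$ corresponding to $p=\nabla h(f)$ the *image* of the marked face $f$. By Lemma 4.6, each marked face of $h^+$ is the image of a run of $k+1$ faces, and each unmarked face is the image of a run of $k$ faces.

### 4.4. Nonperiodic states have trace zero

A *descendant* of $h$ is obtained by finitely many applications of $\sigma$, $\rho$ and Proposition 4.7. These operations are injective by Lemma 4.5, and they intertwine the $\mathbb Z^4$-actions up to automorphisms of $\mathbb Z^4$. They therefore preserve periodicity and nonperiodicity. They also preserve resonance, which says that the graph of $A$ contains a nonzero point of $\mathbb Z^4$.

**Lemma 4.8.** *If a reduced state has $\beta=0$, then $h=f_1(x_1)+f_2(x_2)$, and one of the second differences $f_1'',f_2''$ is constant. In particular, $h$ is periodic.*

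*Proof.* The decomposition follows from $h_{12}=0$. Suppose neither second difference is constant. By stationarity, there is a rectangle $Z$ such that $f_1''$ is not maximal on its two extreme columns and $f_2''$ is not maximal on its two extreme rows. At each vertex, the second differences of $h-1_Z$ are then bounded by those of $h$ at some vertex. So $h-1_Z$ is $K$-stable, a contradiction. ∎

**Lemma 4.9.** *A nonperiodic reduced state has trace zero.*

*Proof.* By Lemma 4.8, every descendant has $\beta>0$. Suppose the trace $a-b$ is positive. Take children repeatedly, first arranging $\beta\le\frac12$ and $a+b\le1$. Each step multiplies the trace by $1/d\ge2$, so we reach a state with $b<0$.

From then on, $\rho$ is not needed and $b$ stays negative. Each step multiplies $a|b|$ by at least 4, while $d>0$ forces $a|b|<1$. Hence $a=0$. It therefore suffices to rule out a nonperiodic state with $a=0$ and $b<0$.

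Choose a marked face $f$ of such a state. Pass to its image in the child, applying $\sigma$ if necessary to make the image marked, and repeat. Infinitely often, the current face belongs to a run of length at least two. Otherwise, from some stage on, $k=1$ and $\sigma$ is applied at every step. Since $d=\beta^2$, each step would replace $\beta$ by $2-1/\beta$. This decreases $1/(1-\beta)$ by 1, which cannot continue forever.

Whenever the run has length at least two, take a neighboring face in the run. Undo the preceding steps, choosing in each run the same position as was occupied by the corresponding image of $f$. This is possible because all marked faces at a given stage are images of runs of the same length. We obtain infinitely many distinct marked faces $f_n$ of the original state.

By Lemma 4.6, $\pi(f_n)-\pi(f)$ is obtained from $\pm(1,1,0,0)$ by a composition of linear maps of $(x,p)$-space. These maps are coordinate rotations and reflections acting on $x$ and $p$ together, the shears $p\mapsto p+j(x_2,x_1)$, and the map $(x,p)\mapsto(-p,x)$. Each preserves the set
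$$\{(s,\epsilon s,\epsilon t,t):s,t\in\mathbb Z,\ \epsilon=\pm1\}.$$
On this set, $x_2p_2=x_1p_1$ and $|x_1|=|x_2|$. But Lemma 2.4(2) gives $p=Ax+o(|x|)$ for the vectors $\pi(f_n)-\pi(f)$. Hence $x_2p_2-x_1p_1=-bx_2^2+o(|x|^2)$ along an unbounded sequence. This forces $b=0$, a contradiction. ∎

### 4.5. Uniqueness at trace zero

We now consider ergodic, jointly stationary pairs $(h,h')$ of reduced $K$-states with the same nonresonant, traceless Hessian $A$. The pair is taken modulo constants and a common linear function. By Lemma 4.8, $0<\beta<1$. Call the pair *aligned* if $g=h-h'$ is $o(|x|)$. By (F2), the children of an aligned pair form an aligned pair.

**Lemma 4.10.** *For a traceless state, the box averages of $\nabla h-Ax$ converge to a limit $m(h)$. A pair is aligned if and only if $m(h)=m(h')$. In that case $|\partial_jg|\le1$, and every function*
$$h_c=\min(h,h'+c),\qquad c\in\mathbb Z,$$
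*is $K$-recurrent with mixed differences in $\{0,1\}$.*

*Proof.* Take the orientation from Lemma 2.4(4). Put $O(x,y)=\frac12$ if the edge is directed from $y$ to $x$, and $O(x,y)=-\frac12$ otherwise. Equality in (2.2) says that $\Delta h=\operatorname{div}O$.

Let $\xi$ be the $L^2$ projection of $O$ onto the closure of the gradients of stationary functions. Then $\xi$ is curl free, has divergence $\Delta h$, and has box averages tending to zero. The edge field $\partial h-Ax-\xi$ is curl free and divergence free, so its components are harmonic. Their increments are stationary, integrable and harmonic, hence constant, and their box averages vanish. Therefore
$$\partial h=Ax+m(h)+\xi.$$

Construct $O'$ and $\xi'$ for $h'$ on the same probability space. If the pair is aligned, averaging over boxes gives $m(h)=m(h')$. Conversely, if $m(h)=m(h')$, then $\partial g=\xi-\xi'$ is the projection of $O-O'$. Summing over the two edge directions,
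$$\sum_j\mathbb E|\partial_jg|^2=\sum_j\mathbb E\big[\partial_jg\,(O_j-O'_j)\big]\le\sum_j\mathbb E|\partial_jg|.$$
Since $g$ is integer valued, equality holds. Thus $|\partial_jg|\le1$, and every edge on which $g$ changes is directed by $O$ toward the smaller value. A bounded gradient with vanishing box averages gives $g=o(|x|)$.

The function $h_c=h-\max(g-c,0)$ is $K$-stable, being a minimum of $K$-stable functions. Reverse every edge on which $\max(g-c,0)$ changes. This function is nondecreasing along the new orientation, so no directed cycle uses a reversed edge, and the orientation remains acyclic. The left sides of (2.2) are the same for $h_c$ with the new orientation as for $h$ with the old one. Any finite nonempty $Z$ has a vertex with no outgoing edge into $Z$, and that vertex is $K$-unstable for $h_c-1_Z$. Hence $h_c$ is $K$-recurrent.

Finally, suppose some $h_c$ has a mixed difference outside $\{0,1\}$. Since $h_{12}$ takes both values 0 and 1, there is a fixed translate $\hat h=(y,z)h$ such that a positive density of faces are branch points of $\hat h-h_c$ for some $c$. In a box of side $R$, only $o(R)$ values of $c$ are relevant, because $g=o(|x|)$. For each, the argument of Lemma 2.4(1) bounds the number of branch points by the boundary sum of $|\partial(\hat h-h)|+1$, which has mean $O(R)$. This is a contradiction. ∎

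For $H=Th$ and $H'=Th'$, put $H_c=\min(H,H'+c)$. Lemma 4.10 for the child pair shows that $H_c$ is recurrent. Monotonicity gives $Th_c\le H_c$ and $T^-H_c\le h_c$. By Lemma 4.5,
$$Th_c=H_c.\tag{4.6}$$

We measure the disagreement of a pair through the functions $h_c-h_{c-1}=1_{\{g\ge c\}}$. A face on which this indicator is nonconstant is of one of two kinds.

- It is *straight* if the indicator has gradient $\pm e_1$ or $\pm e_2$. The face is then marked for both $h_c$ and $h_{c-1}$, or for neither.
- It is a *corner* if the gradient is $\pm(\frac12,\frac12)$ or $\pm(\frac12,-\frac12)$. The face is then marked for exactly one of them.

Summing over $c$, let $s_1,s_0$ be the densities of marked and unmarked straight faces, and let $t_1,t_2$ be the densities of the two types of corner. Define
$$\varphi=\frac{s_1+\frac12(t_1+t_2)}{\beta},\qquad\bar\varphi=\frac{s_0+\frac12(t_1+t_2)}{1-\beta},\qquad t=\min(t_1,t_2).$$
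Then
$$D:=\mathbb E|\partial_1g|+\mathbb E|\partial_2g|=\beta\varphi+(1-\beta)\bar\varphi.\tag{4.7}$$

The symmetry $\rho$ preserves these quantities, so we assume $a+b\le1$. The symmetry $\sigma$ exchanges $\varphi$ and $\bar\varphi$ and preserves $D$ and $t$. A superscript $+$ refers to the child of $(h,h')$, and a superscript $-$ to the child of $(\sigma h,\sigma h')$. Let $\bar d$ be the value of $d$ for $\sigma h$.

**Lemma 4.11.** *For an aligned pair,*
$$(k+\beta^+)\varphi\le(k+1)\beta^+\varphi^++k(1-\beta^+)\bar\varphi^+-kt^+,\tag{4.8}$$
$$D\le dD^++\bar dD^-+2t,\tag{4.9}$$
$$D\le12\min(\beta,1-\beta).\tag{4.10}$$

*Proof.* Let $\mathcal E_c\subset\mathbb R^4$ be the set of points $\pi(f)$ for the marked faces of $h_c$. Summed over $c$, half the density of $\mathcal E_c\triangle\mathcal E_{c-1}$ is $\beta\varphi$.

By (4.6) and Lemma 4.6, we can also count this symmetric difference one face $p$ of the child at a time. At a straight face, the two runs are disjoint and have the same length, $k$ or $k+1$. At a corner, they have lengths $k$ and $k+1$. They are disjoint for one type of corner, contributing $k+\frac12$, and nested for the other, contributing only $\frac12$. Densities for the child are multiplied by $d$, and $\beta=d(k+\beta^+)$. This proves (4.8).

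For (4.9), fix $c$ and a row of faces. Match the marked faces of $h_c$ with those of $h_{c-1}$ having the same value of $\nabla_2$. Match the unmarked faces according to the value of $x_1-\nabla_2$. The *cost* of a matched pair is the absolute difference between its two values of $\nabla_1$.

For fixed $p_2$, the first gradient coordinate of the marked face in row $x_2$ is a monotone function of $x_2$. By Lemma 4.6, its inverse staircase is $-\partial_2H_c$. The area between two staircases can be summed in either coordinate. So the cost of the marked pairs, summed over $c$, has density $d\,\mathbb E|\partial_2(H-H')|$, with the expectation taken for the child pair. Applying $\sigma$ gives the corresponding formula for the unmarked pairs, with $\bar d$ in place of $d$.

Now cut the row at the vertical edges where $\partial_21_{\{g\ge c\}}=0$. Both matchings preserve each finite block. Semi-infinite blocks do not occur, by stationarity, and an uncut row contributes nothing to $\partial_1g$. A finite block on which the indicator is nonconstant is either a single straight face or a horizontal run with a corner at each end. In both cases,
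$$\sum_{\text{block}}|\nabla_11_{\{g\ge c\}}|=1.$$
The cost in the block is at least $|\sum_{\text{block}}\nabla_11_{\{g\ge c\}}|$. This equals 1 unless the block has one corner of each type, and such blocks have density at most $t$. Hence $\mathbb E|\partial_1g|$ is at most the total cost plus $t$. Adding the same estimate for columns proves (4.9).

For (4.10), match the marked faces of $h$ and $h'$ with the same $(x_1,p_1)$. These pairs have density $\beta$. By the same staircase identity, $|X-X'|$ has density $\mathbb E|\partial_1g|$, while $|Y-Y'|$ has density $d\,\mathbb E|\partial_1(H-H')|\le d$. Lemma 4.6 gives
$$X-x_1=(\nabla_1H-\nabla_2H)(p_1,Y).$$
We have $|H_{12}|\le k+1$ and $|\partial_j(H-H')|\le1$. Equality in (2.2) for the child gives $|H_{22}|\le2$. Therefore
$$|X-X'|\le2+(k+3)|Y-Y'|.$$
So $\mathbb E|\partial_1g|\le2\beta+(k+3)d\le6\beta$. The same bound holds for $\partial_2g$, and applying $\sigma$ completes the proof. ∎

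**Proposition 4.12.** *For an aligned pair, $h-h'$ is constant.*

*Proof.* Let $\varphi_*$ be the supremum of $\varphi$ over all aligned pairs, for all $K$ and all nonresonant traceless Hessians. It is finite by (4.7) and (4.10), and it also bounds $\bar\varphi$ and $D$. Suppose $\varphi_*>0$, and define the *defect* of a pair by
$$\eta=\varphi_*-D+t\ge0.$$
By (4.7) and (4.8), $(k+\beta^+)(\varphi_*-\varphi)\ge k\eta^+$. Since $k\ge1$, this and its image under $\sigma$ give
$$\eta^+\le2(\varphi_*-\varphi),\qquad\eta^-\le2(\varphi_*-\bar\varphi).\tag{4.11}$$
In particular, there are pairs with arbitrarily small defect.

Put $\delta=\varphi_*/24$. By (4.10), any pair with $\eta\le\varphi_*/2$ has $\delta\le\beta\le1-\delta$. Take a pair with very small $\eta$. By (4.7), both $\varphi$ and $\bar\varphi$ are within $\eta/\delta$ of $\varphi_*$. By (4.11), both children have defect at most $2\eta/\delta\le\varphi_*/2$. Hence $\beta^+,\beta^-\ge\delta$, and
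$$d+\bar d\le\frac{\beta}{1+\delta}+\frac{1-\beta}{1+\delta}=\frac1{1+\delta}.$$
Now (4.9) yields
$$\varphi_*-\eta\le D\le\frac{\varphi_*}{1+\delta}+2\eta,$$
which is false for small $\eta$. So $\varphi_*=0$, and $D=0$ for every aligned pair. ∎

### 4.6. Proofs of the theorems

We return to writing $A$ for the Hessian of $v$.

*Proof of Theorem 4.1.* **Nonresonant Hessians.** Such a state is not periodic, so $\operatorname{tr}A=2$ by Lemma 4.9. Also $A\in\partial\Gamma$, as in Lemma 3.1.

Conversely, let $A\in\partial\Gamma$ have trace 2, and let peaks $P$ tend to $A$. Under $\mu_P$, we have $\mathbb EJ_P=0$, so the second differences are bounded in $L^2$. Any subsequential limit has mean Hessian $A$ and $\mathbb EJ_A\ge0$. By the end of the proof of Lemma 3.1, the Hessians of its ergodic components lie on a rank-one line through $A$. Their traces are at least 2 and have mean 2, so they all equal $A$. This proves existence, and uniqueness will imply $\mu_P\to\mu_A$.

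For uniqueness, take two states with Hessian $A$, possibly equal. Reduce both, and let $\nu,\nu'$ be their invariant measures. The element $(y,z)$ shifts $m$ by $Ay$ modulo $\mathbb Z^2$, and $A\mathbb Z^2+\mathbb Z^2$ is dense by nonresonance. So $m$ maps both $\nu$ and $\nu'$ to Lebesgue measure on $\mathbb R^2$.

Disintegrate over $m$ and form the invariant coupling $\int\nu_m\otimes\nu'_m\,dm$. Its ergodic components are aligned pairs, by Lemma 4.10. By Proposition 4.12, the coupling is supported on the diagonal. Thus $\nu_m=\nu'_m$ is a point mass for almost every $m$. The two states coincide, and $\Delta v(0)$ is a $\mathbb Z^2$-periodic function $\Phi_A$ of $m$. Translating gives $\Delta v(x)=\Phi_A(m+Ax)$.

**Resonant Hessians.** Suppose such a state is not periodic, and reduce it. By Lemma 4.9 it is traceless, so $\alpha=a+i\beta$ lies in $\mathbb Q(i)$. Passing to the child replaces $\alpha$ by $1/\bar\alpha-ik$, where $|\alpha|^2=d<1$. This strictly decreases the norm of the denominator of $\alpha$ in $\mathbb Z[i]$, and $\rho$ preserves that norm. So some descendant has $\beta=0$, contrary to Lemma 4.8.

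It remains to find the direction of the period when $A$ has the form (2.1) with $\theta<1$. The proof of Lemma 4.9 shows that some descendant $\hat h$ has $\beta=0$. It has positive trace, and in Lemma 4.8 we may suppose $f_1''\equiv j$. If $f_2''$ is also constant, then $v$ has two independent periods. Since $w$ has rational direction, some period is then orthogonal to $w$.

Otherwise, take a rectangle $Z$ with at least two columns, on whose two extreme rows $f_2''$ is not maximal. Some vertex is unstable for $\hat h-1_Z$. Hence $j+1\ge1+\kappa$ and $M\ge1-\kappa$, for some $\kappa\in K$ and some value $M$ of $f_2''$. Stability of $\hat h$ forces $\kappa=j$. Thus $jQ$ is $K$-recurrent, and by Lemma 2.2 no $K$-stable function has Hessian strictly above $\operatorname{diag}(j,-j)$.

Let $y$ be the period of $v$ corresponding to the period $e_1$ of $\hat h$, and let $e\perp y$ be a unit vector. Suppose $e$ is not parallel to $w$. Then $B=A-\varepsilon\,e\otimes e$ is strictly below $P$. For $B<B'<P$, the function
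$$o_P(x)+\min_{z\in\mathbb Z^2}\Big(z\cdot x+\big\lfloor\tfrac12z\cdot(P-B')^{-1}z\big\rfloor\Big)$$
has Laplacian at most 3 and differences $B'x+O(1)$.

Take $\varepsilon$ small and $B'$ close to $B$, and apply to this function the operations leading from $v$ to $\hat h$. By Lemma 4.4, the result is $K$-stable. Near $A$, the induced map on Hessians is strictly order preserving. Since $By=Ay$, it sends $B$ to a small perturbation of the Hessian of $\hat h$ in the direction $e_2\otimes e_2$, which is still at least $\operatorname{diag}(j,-j)$. So the image of $B'$ is strictly above $\operatorname{diag}(j,-j)$, a contradiction. Hence $y\perp w$. ∎

*Proof of Theorem 4.2.* Let $A=D^2u(x)$ at a point where Lemma 3.1 applies. Then $A$ lies between two ordered elements of $\partial\Gamma$, so $A\in\partial\Gamma$. If $\operatorname{tr}A=2$, all ergodic components of $\mu_x$ have Hessian $A$, and Theorem 4.1 gives the result.

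Otherwise write $A$ as in (2.1). If the components do not all have Hessian $A$, one of them has Hessian $B\ge A$ with $B\ne A$. Since $P$ is the only peak above $A$, we have $A\le B\le P$. Hence $A\ne P$, and the line in Lemma 3.1 passes through $P$. In all cases, the Hessians of the components lie on the segment $[A_0,P]$.

A state with Hessian $P$ equals $\mu_P$, by Lemma 2.4(2) and Proposition 2.3(3). This settles the case $A=P$. If $A$ is nonresonant, then so is every point of $[A_0,P)$. By Theorem 4.1, the only available states are $\mu_P$ and $\mu_{A_0}$, and the mean Hessian fixes their weights. If $A\ne P$ is resonant, then the whole segment is resonant, and all components are periodic. ∎

The theorem in the introduction is the case of constant $D^2u$. For the example given there,
$$A=\frac{4-\sqrt2}{7}\begin{pmatrix}4&1\\1&2\end{pmatrix}.$$
This matrix is nonresonant and lies on the cone of $P=\operatorname{diag}(2,1)$, whose pattern is identically 3. Thus $\theta=\operatorname{tr}A-2=(10-6\sqrt2)/7$. Under $\mu_{A_0}$, the heights are the indegrees of an acyclic orientation, by Lemma 2.4(4). A $2\times2$ block of 3's would contain a directed cycle, so the limiting frequency of such blocks is exactly $\theta$.

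Theorem 4.2 also applies to the single-source sandpile. By the least action principle, the odometer of $n^2$ grains placed at the origin is recurrent on the set of toppled vertices other than the origin. By [10], it satisfies (H) on $\Omega=\{u>0\}\setminus\{0\}$, where $u$ is the limiting odometer.

## 5. Open questions

At a resonant Hessian other than a peak, we have shown that the local limits are made of periodic states, but not that the local limit is unique. Hypothesis (H) alone cannot give uniqueness. For example, $\frac12x_2(x_2+1)+f(x_1)$ is recurrent whenever $f''$ takes values in $\{2,3\}$, so the Hessian does not determine the spacing of the stripes. For the identity on a resonant ellipse, does the boundary select a limiting spacing?

The disc is the simplest such case. Here $A=\mathrm{Id}$, and Lemma 4.8 shows that each ergodic component of a local limit is constant along rows or along columns. Its lines have heights 1, 2 and 3, with 1 and 3 equally frequent. In particular, the proportion of empty sites tends to zero. The simulation in [9] suggests that the lines of 1's and 3's also have vanishing density, which we have not proved.

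It would also be interesting to describe the level sets of $\Phi_A$, which we expect to have fractal boundaries, and to find the length scale on which the periodic and quasi-periodic phases separate.

## References

1. P. Arnoux and S. Ito, Pisot substitutions and Rauzy fractals, *Bull. Belg. Math. Soc. Simon Stevin* 8 (2001).
2. R. M. Burton and M. Keane, Density and uniqueness in percolation, *Comm. Math. Phys.* 121 (1989).
3. S. Caracciolo, G. Paoletti and A. Sportiello, Conservation laws for strings in the Abelian sandpile model, *Europhys. Lett.* 90 (2010).
4. S. Caracciolo, G. Paoletti and A. Sportiello, Deterministic Abelian sandpile and square-triangle tilings, arXiv:1508.06107.
5. D. Dhar, Self-organized critical state of sandpile automaton models, *Phys. Rev. Lett.* 64 (1990).
6. R. Kaiser, On the central square of constant height of the identity sandpile in square boxes with wired boundary conditions, arXiv:2612.11003.
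7. N. Kalinin and M. Shkolnikov, Sandpile solitons via smoothing of superharmonic functions, arXiv:1711.04285.
8. L. Levine, W. Pegden and C. K. Smart, The Apollonian structure of integer superharmonic matrices, *Ann. of Math.* 186 (2017).
9. A. Melchionna, The sandpile identity element on an ellipse, arXiv:2007.05792.
10. W. Pegden and C. K. Smart, Convergence of the Abelian sandpile, *Duke Math. J.* 162 (2013).
11. W. Pegden and C. K. Smart, Stability of patterns in the Abelian sandpile, *Ann. Henri Poincaré* 21 (2020).
12. V. Šverák, On Tartar's conjecture, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 10 (1993).
13. C. Viterbo, Symplectic topology as the geometry of generating functions, *Math. Ann.* 292 (1992).
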